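\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\epsilon}

\title{Antipodes vs.\ Girth:\\ On the Optimal Dimension for Embedding General Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, for every fixed distortion and up to a logarithmic factor, the dimension needed to embed all $n$-point metric spaces into $\ell_\infty$. In 1996, Matou\v{s}ek showed that dimension $O(k\,n^{1/k}\log n)$ suffices for distortion $2k-1$. The exponent $1/k$ was known to be optimal for $k\in\{1,2,3,5\}$, and for other $k$ only under the Erd\H{o}s girth conjecture. We prove unconditionally, for every $k$, that any fixed distortion below $2k+1$ requires dimension $\Omega(n^{1/k})$. The proof uses a single explicit graph, in which one coordinate can separate only a few of the nearly antipodal pairs.

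We also study the problem of Johnson and Lindenstrauss, where the target norm may depend on the metric. The same construction shows that distortion $D$ requires dimension $\Omega(n^{1/\lfloor D\rfloor})$ in every norm, and we prove that dimension $\tilde O(n^{1/\lceil D/2\rceil})$ always suffices. Thus for $2<D<3$ the optimal dimension is $\tilde\Theta(\sqrt n)$, whereas $\ell_\infty$ requires $\Theta(n)$. For homogeneous metric spaces, such as vertex-transitive graphs, we show that the optimal exponent is exactly $1/\lfloor D\rfloor$ for every non-integer $D$.
\end{abstract}
{\bf MSC classification codes:} 46B85, 30L05, 05C12, 05C48, 68R12

\section{Introduction}
A basic way to compress a finite metric space $(X,d)$ is to represent its points by vectors with few coordinates. An embedding $f$ of $X$ into a normed space has \emph{distortion} $D\ge1$ if, after scaling,
\begin{equation}\label{eq:distortion}
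\forall x,y\in X,\qquad \frac1D\cdot d(x,y)\le\|f(x)-f(y)\|\le d(x,y)~.
\end{equation}
The standard target is $\ell_\infty$, which contains an isometric copy of every finite metric. Let $\dim_\infty(n,D)$ be the least $m$ such that every metric space with at most $n$ points embeds into $\ell_\infty^m$ with distortion $D$. Matou\v{s}ek~\cite{Mat96} proved that for every integer $k\ge1$,
\begin{equation}\label{eq:Matousek}
\dim_\infty(n,2k-1)=O(k\cdot n^{1/k}\cdot\log n)~.
\end{equation}
He also showed that the resulting exponent $1/\lfloor\frac{D+1}{2}\rfloor$ is optimal for $D\in[1,7)\cup[9,11)$, so that in this range the exponent is a step function of the distortion.

The restriction on $D$ comes from extremal graph theory. The lower bound starts with an $n$-vertex graph of girth at least $2k+2$. Its subgraphs must receive different embeddings when $D<2k+1$, and counting them shows that the dimension is at least proportional to the average degree (see~\cite[Chapter 15]{Mat02}). The Erd\H{o}s girth conjecture asserts that average degree $\Omega(n^{1/k})$ is attainable, but this is known only for $k\in\{1,2,3,5\}$ (see~\cite{Ben66}). For large $k$, the graphs of Lazebnik, Ustimenko and Woldar~\cite{LUW95} give an exponent of about $\frac{2}{3k}$. This leaves a polynomial gap, which is our main subject.

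\begin{question}\label{q:linfty}
Is the exponent in Matou\v{s}ek's embedding into $\ell_\infty$ optimal for every distortion?
\end{question}

\paragraph{Arbitrary norms.}
An older version of the problem, raised by Johnson and Lindenstrauss~\cite{JL84} and by Bourgain~\cite{Bou85}, allows the norm to be chosen after seeing the metric. Let $\dim(X,D)$ be the least dimension of a normed space into which $X$ embeds with distortion $D$, and let $\dim(n,D)$ be its maximum over spaces with at most $n$ points. Arias-de-Reyna and Rodr\'{\i}guez-Piazza~\cite{AR92} proved that $\dim(n,D)=\Theta(n)$ for every fixed $D<2$. In general $\dim(n,D)=n^{\Theta(1/D)}$ for fixed $D$, where the upper bound is due to Johnson, Lindenstrauss and Schechtman~\cite{JLS87}, and the lower bound is due to Matou\v{s}ek~\cite{Mat96} and again uses graphs of large girth. To our knowledge, the best exponent in an upper bound has been that of~\eqref{eq:Matousek}, which makes no use of the freedom to choose the norm.

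\begin{question}\label{q:norms}
What is the optimal exponent when the norm may depend on the metric? Is it ever smaller than the exponent for $\ell_\infty$?
\end{question}

\subsection{Results: Old and New}
We answer Question~\ref{q:linfty} completely and Question~\ref{q:norms} in part. Table~\ref{tab:results} compares our bounds with the earlier ones.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|ll|c|c|lr|}
\hline
\multicolumn{6}{|c|}{\textbf{Embedding into $\ell_\infty$}}\\ \hline
&\textbf{Distortion $D$}&\textbf{Old lower}&\textbf{Old upper}&\multicolumn{2}{c|}{\textbf{New}}\\ \hline
1.&$[7,9)$&$1/5$&$1/4$&$=1/4$&Cor.~\ref{cor:linfty}\\ \hline
2.&$[11,13)$&$1/8$&$1/6$&$=1/6$&Cor.~\ref{cor:linfty}\\ \hline
3.&$[2k-1,2k+1)$&$\approx 2/(3k)$&$1/k$&$=1/k$&Cor.~\ref{cor:linfty}\\ \hline\hline
\multicolumn{6}{|c|}{\textbf{Embedding into a Norm that Depends on the Metric}}\\ \hline
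4.&every $D$&$\approx 2/(3D)$&$1/\lfloor\frac{D+1}{2}\rfloor$&$\ge1/\lfloor D\rfloor$&Thm.~\ref{thm:normLB}\\
&&&&$\le1/\lceil D/2\rceil$&Thm.~\ref{thm:normUB}\\ \hline
5.&$(2,3)$&$1/2$&$1$&$=1/2$&Cor.~\ref{cor:norms}\\ \hline
6.&$D\notin\Z$, homogeneous $X$&$\Omega(1/D)$&$1/\lfloor\frac{D+1}{2}\rfloor$&$=1/\lfloor D\rfloor$&Cor.~\ref{cor:hom}\\ \hline
\end{tabular}
\caption{\small\it The exponent of $n$ in the worst-case dimension. The old upper bounds are from~\cite{Mat96}. The old lower bounds in lines 1--5 are what the arguments of~\cite{Mat96} yield from generalized polygons and the graphs of~\cite{LUW95}, and the one in line 6 is from~\cite{Nao17}. The symbol $\approx$ refers to large $k$ or $D$. Line 3 answers Question~\ref{q:linfty}, and lines 4--6 address Question~\ref{q:norms}.}
\label{tab:results}
\end{table}

\paragraph{Embeddings into $\ell_\infty$.}
Our main result, Theorem~\ref{thm:linfty}, is that $\dim_\infty(n,D)=\Omega(n^{1/k})$ for every integer $k\ge1$ and every fixed $D<2k+1$. Hence the optimal exponent is $1/\lfloor\frac{D+1}{2}\rfloor$ for all $D$, and it jumps exactly at the odd integers.

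Our starting point is the argument by which Filtser, Gottlieb and Krauthgamer~\cite[Theorems 3.2, 3.3 and 5.1]{FGK20} separate $\ell_\infty$-embeddings from distance labelings. They take one symmetric space, such as a cycle or a cross-polytope, and show that each coordinate can take care of at most one antipodal pair. Their examples concern distortion below $2$. What matters for us is that such an argument needs no large family of metrics, and producing such a family was the only role of girth.

We carry the argument to large distortion. We construct an expander of degree about $n^{1/k}$ in which every vertex is at distance at least $2k+2$ from its antipode. A vertex and a \emph{neighbor} of its antipode are then at distance at least $2k+1$. We show that a $1$-Lipschitz coordinate separates only an $O(n^{-1/k})$ fraction of these pairs by noticeably more than $1$. The graph is allowed to have many short cycles.

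\paragraph{General norms.}
The same construction gives $\dim(n,D)=\Omega(n^{1/\lfloor D\rfloor})$, see Theorem~\ref{thm:normLB}. This is the exponent that the method of~\cite{Mat96} would give under the girth conjecture, so the exponent is new when $\lfloor D\rfloor\notin\{1,2,3,5\}$. In the other direction, Theorem~\ref{thm:normUB} shows that in dimension $\tilde O(n^{1/k})$, a suitable norm lowers the distortion from $2k-1$ to $2k-2+\eps$. This determines the exponent for $2<D<3$. Together with Theorem~\ref{thm:linfty}, it also shows that $\ell_\infty$ is polynomially worse than the best norm whenever $2j<D<2j+1$ for an integer $j\ge1$.

\paragraph{Homogeneous metrics.}
A metric space is \emph{homogeneous} if its isometries act transitively on it. Our hard examples have this property. Theorem~\ref{thm:hom} embeds every such space with distortion $k+\eps$ into a normed space of dimension $\tilde O(n^{1/k})$, which matches Theorem~\ref{thm:normLB}. For this class and large $D$, the dimension required by $\ell_\infty$ is therefore about the square of that required by the best norm. We do not know whether this upper bound extends to all metrics.

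\subsection{Related Work}
Expanders have been used for dimension lower bounds since the work of Linial, London and Rabinovich~\cite{LLR95}. Lee, Mendel and Naor~\cite{LMN05} showed that they require dimension $n^{c/D}$ in $\ell_\infty$, and Naor~\cite{Nao17} extended this to all norms. Here $c>0$ is an unspecified constant, so these results do not identify the exponent. Like~\cite{LLR95,Nao17}, our proof of Theorem~\ref{thm:normLB} combines a spectral estimate with John's theorem. For distortion $\Omega(\log n)$, the order of $\dim(n,D)$ was determined by Altschuler and Tikhomirov~\cite{AT25}, matching upper bounds from~\cite{Mat96,ABN11}. See~\cite{Nao18} for a survey.

The ingredients of our graph are classical. The moment curve underlies Wenger's graphs~\cite{Wen91}. The closest construction in spirit is Alon's pseudorandom triangle-free graph~\cite{Alo94}, an abelian Cayley graph in which an independence property of the generators excludes certain short walks, while character sums control the spectrum. Replacing vertices by two distant copies also appears in the lower bound of~\cite{Mat96} for general norms. Our upper bounds use the sampled hierarchy of Thorup and Zwick~\cite{TZ05}, their method for choosing centers with small clusters~\cite{TZ01}, and a ball-growing argument as in~\cite{Mat96}.

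\subsection{Preliminaries}
Metric spaces are finite, $n\ge2$, and normed spaces are real. We write $a_+=\max\{a,0\}$ and $\log=\log_2$, and $\tilde O,\tilde\Theta$ hide powers of $\log n$. When a parameter is called fixed, hidden constants may depend on it. The closed ball of radius $r$ around $x$ is $B(x,r)$, and $d(x,A)=\min_{a\in A}d(x,a)$. For nonempty $A$, the function $d(\cdot,A)$ is $1$-Lipschitz. For a prime $p$ and $a\in\F_p$, let $e(a)=\exp(2\pi\mathrm{i}a/p)$. We use three classical theorems.

\begin{description}
\item[Weil's bound~\cite{Wei48}.] If $P\in\F_p[t]$ has degree $r$ with $1\le r<p$, then $\big|\sum_{t\in\F_p}e(P(t))\big|\le(r-1)\sqrt p$.
\item[John's theorem~\cite{Joh48}.] Every $m$-dimensional normed space has a Euclidean norm $|\cdot|$ such that $|w|\le\|w\|\le\sqrt m\,|w|$ for all $w$.
\item[The Johnson--Lindenstrauss lemma~\cite{JL84}.] For every set $W$ of $N\ge2$ vectors in $\ell_2$ and $\delta\in(0,1)$, there is a linear map $\Pi$ into $\R^m$, where $m=O(\delta^{-2}\log N)$, such that $|\langle\Pi a,\Pi b\rangle-\langle a,b\rangle|\le\delta\|a\|_2\|b\|_2$ for all $a,b\in W$. (This follows from the usual form by polarization.)
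\end{description}

\section{Antipodal Expanders}\label{sec:graph}
In this section we construct the graph used in both lower bounds. For a function $g$ on the vertices of a graph, let $Mg(x)$ denote the average of $g$ over the neighbors of $x$.

\begin{lemma}\label{lem:graph}
Let $k\ge1$ be an integer, let $p>2k$ be a prime, and set $\lambda=2k/\sqrt p$. There is a $(p-1)$-regular vertex-transitive bipartite graph $G=(V=L\cup R,E)$ with $|L|=|R|=2p^k$, and an automorphism $x\mapsto\bar x$ of order two that preserves each side, such that:
\begin{enumerate}
\item[(1)] Distant antipodes: $d_G(x,\bar x)\ge2k+2$ for every $x\in V$.
\item[(2)] Expansion: if $g:V\to\R$ sums to zero on $L$ and on $R$, then $\|Mg\|_2\le\lambda\|g\|_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Gamma=\F_p^k\times\Z_2$. For nonzero $t\in\F_p$, set $b(t)=0$ if $t$ is a square and $b(t)=1$ otherwise, and define
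\[
\gamma(t)=\big(t,t^2,\dots,t^k,b(t)\big)\in\Gamma~.
\]
Let $L=\{a_L\mid a\in\Gamma\}$ and $R=\{a_R\mid a\in\Gamma\}$ be two copies of $\Gamma$, and join $a_L$ to $(a+\gamma(t))_R$ for every $a\in\Gamma$ and $t\ne0$. Translations by elements of $\Gamma$ are automorphisms, and so is the map that exchanges $a_L$ with $(-a)_R$. Thus $G$ is vertex-transitive. The \emph{antipode} $\bar x$ is the translate of $x$ by $z=(0,\dots,0,1)$.

\paragraph{Distant antipodes.}
A walk from $x$ to $\bar x$ has even length $2j$, with $j$ steps from $L$ to $R$ and $j$ steps from $R$ to $L$. It therefore gives nonzero $s_1,\dots,s_j,t_1,\dots,t_j\in\F_p$ with
\begin{equation}\label{eq:walk}
\sum_{i=1}^j\gamma(s_i)-\sum_{i=1}^j\gamma(t_i)=z~.
\end{equation}
Suppose that $j\le k$. The first $j$ coordinates of~\eqref{eq:walk} say that $\sum_is_i^r=\sum_it_i^r$ for $r=1,\dots,j$. Since $p>j$, Newton's identities imply that the two sequences have the same elementary symmetric functions. They are then the roots of the same polynomial, so they are equal as multisets. Hence the left side of~\eqref{eq:walk} is zero, a contradiction.

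\paragraph{Expansion.}
Identify each side with $\Gamma$. Then $M$ takes functions on $R$ to functions on $L$ by the convolution $Tg(a)=\frac1{p-1}\sum_{t\ne0}g(a+\gamma(t))$, and it takes functions on $L$ to functions on $R$ by the adjoint of $T$. The characters of $\Gamma$ are an orthogonal eigenbasis of $T$, and the nontrivial ones span the functions of sum zero. So it suffices to bound their eigenvalues by $\lambda$ in absolute value. The character indexed by $(\xi,\eta)\in\F_p^k\times\{0,1\}$ has eigenvalue $S/(p-1)$, where
\[
S=\sum_{t\ne0}(-1)^{\eta\, b(t)}\,e(P(t))\qquad\text{and}\qquad P(t)=\xi_1t+\dots+\xi_kt^k~.
\]
If $\xi=0$ and $\eta=1$, then $S=0$. If $\xi\ne0$ and $\eta=0$, then $|S|\le(k-1)\sqrt p+1$ by Weil's bound. If $\xi\ne0$ and $\eta=1$, fix a non-square $\nu$ and write
\[
S=\frac12\Big(\sum_{s\in\F_p}e(P(s^2))-\sum_{s\in\F_p}e(P(\nu s^2))\Big)~.
\]
Both polynomials in $s$ are nonconstant and have degree at most $2k<p$, so Weil's bound applies again. In all cases $|S|\le(2k-1)\sqrt p$. Finally, $(2k-1)\sqrt p/(p-1)\le2k/\sqrt p$ because $p\ge2k$.
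\end{proof}

Property (2) yields the usual mixing inequality~\cite{AC88}. Let $(x,y)\in L\times R$ be a uniformly random edge, and let $A\subseteq L$ and $B\subseteq R$ have densities $\alpha=|A|/|L|$ and $\beta=|B|/|R|$. Then
\begin{equation}\label{eq:mixing}
\big|\Pr[x\in A,\ y\in B]-\alpha\beta\big|\le\lambda\sqrt{\alpha\beta}~.
\end{equation}
Indeed, the left side equals $|\langle\mathbf 1_A,Mg\rangle|/|L|$ for $g=\mathbf 1_B-\beta\mathbf 1_R$. This function sums to zero on both sides and has $\|g\|_2\le\sqrt{|B|}$, so~\eqref{eq:mixing} follows by Cauchy--Schwarz.

\paragraph{The hard space.}
Given $n$ and $k$ with $n^{1/k}>16k$, Bertrand's postulate provides a prime $p$ with $\frac12(n/4)^{1/k}<p\le(n/4)^{1/k}$. In particular $p>n^{1/k}/8>2k$. Let $X_{n,k}$ be the vertex set of the corresponding graph $G$, with the metric $d=\min\{d_G,2k+2\}$. This space is homogeneous, has $4p^k\le n$ points, and satisfies
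\begin{equation}\label{eq:lambda}
\lambda^2\le\frac{32k^2}{n^{1/k}}~.
\end{equation}

\section{Embeddings into $\ell_\infty$}\label{sec:linfty}
We now prove the main result.

\begin{theorem}\label{thm:linfty}
For all integers $k\ge1$ and $n\ge2$, and every $1\le D<2k+1$,
\[
\dim_\infty(n,D)\ge\Big(\frac1D-\frac1{2k+1}\Big)\cdot\frac{n^{1/k}}{128k^2}~.
\]
\end{theorem}

The idea is to apply the mixing inequality twice. The set where a $1$-Lipschitz coordinate exceeds $t+1$ has no edges to the set where it is at most $t$, so the product of their densities is small. Replacing one of the sets by its antipodal image does not change its density, and thus creates only a few edges. These edges correspond to the nearly antipodal pairs that the coordinate separates at level $t$.

\begin{proof}[Proof of Theorem~\ref{thm:linfty}]
If $n^{1/k}\le16k$, the bound is less than $1$ and two points suffice. Otherwise, consider $X_{n,k}$. Throughout, $(x,y)\in L\times R$ is a uniformly random edge. The pair $x,\bar y$ is always far apart:
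\begin{equation}\label{eq:far}
d(x,\bar y)\ge d(y,\bar y)-d(x,y)=2k+1~.
\end{equation}

\begin{claim}\label{clm:coordinate}
Every $1$-Lipschitz function $h:X_{n,k}\to\R$ satisfies
\[
\E\big(|h(x)-h(\bar y)|-1\big)_+\le4(2k+1)\lambda^2~.
\]
\end{claim}
\begin{proof}
After adding a constant, $h$ takes values in $[0,2k+2]$. For $t\in\R$, define
\[
A_t=\{u\in L\mid h(u)>t+1\}\qquad\text{and}\qquad B_t=\{v\in R\mid h(v)\le t\}~,
\]
and let $\alpha_t,\beta_t$ be their densities. As $h$ is $1$-Lipschitz, no edge joins $A_t$ to $B_t$. By~\eqref{eq:mixing} we get $\alpha_t\beta_t\le\lambda\sqrt{\alpha_t\beta_t}$, and hence $\sqrt{\alpha_t\beta_t}\le\lambda$. The set $\{\bar v\mid v\in B_t\}\subseteq R$ also has density $\beta_t$, so a second application of~\eqref{eq:mixing} gives
\[
\Pr[x\in A_t,\ \bar y\in B_t]\le\alpha_t\beta_t+\lambda\sqrt{\alpha_t\beta_t}\le2\lambda^2~.
\]
For a given edge $(x,y)$, this event holds exactly when $h(\bar y)\le t<h(x)-1$. These values of $t$ form a subset of $[0,2k+1]$ of length $(h(x)-h(\bar y)-1)_+$. Therefore
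\[
\E\big(h(x)-h(\bar y)-1\big)_+=\int_0^{2k+1}\Pr[x\in A_t,\ \bar y\in B_t]\,dt\le2(2k+1)\lambda^2~.
\]
Adding the same inequality for $-h$ proves the claim.
\end{proof}

Let $f=(f_1,\dots,f_m):X_{n,k}\to\ell_\infty^m$ satisfy~\eqref{eq:distortion}. Each $f_i$ is $1$-Lipschitz, and by~\eqref{eq:far}, for every edge $(x,y)$ some coordinate has $|f_i(x)-f_i(\bar y)|\ge(2k+1)/D$. Taking expectations,
\[
\frac{2k+1}{D}-1\le\sum_{i=1}^m\E\big(|f_i(x)-f_i(\bar y)|-1\big)_+\le4m(2k+1)\lambda^2~.
\]
Dividing by $2k+1$ and substituting~\eqref{eq:lambda} completes the proof.
\end{proof}

Combining the theorem with~\eqref{eq:Matousek} answers Question~\ref{q:linfty}.

\begin{corollary}\label{cor:linfty}
For every fixed $D\ge1$ and $k=\lfloor\frac{D+1}{2}\rfloor$,
\[
\Omega(n^{1/k})\le\dim_\infty(n,D)\le O(n^{1/k}\log n)~.
\]
\end{corollary}

\section{General Norms}\label{sec:norms}
In this section the target norm may depend on the metric. We first prove the lower bound. We then give a general way to construct a low-dimensional norm, and apply it to arbitrary metrics.

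\subsection{Lower Bound}
An arbitrary norm cannot be examined one coordinate at a time. We work instead with the vector joining the images of two antipodal points.

\begin{theorem}\label{thm:normLB}
For all integers $k\ge1$ and $n\ge2$, there is a homogeneous metric space $X$ with at most $n$ points such that for every $1\le D<k+1$,
\[
\dim(X,D)\ge\Big(1-\frac{D}{k+1}\Big)^2\cdot\frac{n^{1/k}}{32k^2}~.
\]
\end{theorem}
\begin{proof}
As before, we may assume that $n^{1/k}>16k$, and we take $X=X_{n,k}$. Let $f$ be an embedding into an $m$-dimensional normed space that satisfies~\eqref{eq:distortion}. Set $g(x)=f(x)-f(\bar x)$ and $N=(\E\|g(x)\|^2)^{1/2}$, where $x\in V$ is uniform. Since $d(x,\bar x)=2k+2$, we have $N\ge(2k+2)/D$.

If $x,y$ are adjacent then so are $\bar x,\bar y$, and hence $\|g(x)-g(y)\|\le2$. Averaging over the neighbors $y$ of $x$ gives $\|g(x)\|\le2+\|Mg(x)\|$.

Since $g(\bar x)=-g(x)$, the function $g$ sums to zero on each side. Let $|\cdot|$ be the Euclidean norm from John's theorem. Applying property (2) of Lemma~\ref{lem:graph} to each coordinate of $g$ in an orthonormal basis,
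\[
\E\|Mg(x)\|^2\le m\cdot\E|Mg(x)|^2\le m\lambda^2\cdot\E|g(x)|^2\le m\lambda^2N^2~.
\]
By Minkowski's inequality, $N\le2+\lambda\sqrt m\,N$. Thus $\lambda\sqrt m\ge1-\frac2N\ge1-\frac{D}{k+1}$, and~\eqref{eq:lambda} gives the stated bound.
\end{proof}

\subsection{Compression Lemma}
In $\ell_\infty$, each function used to separate points costs one dimension. A general norm can accommodate many more functions, provided that few of them are nonzero at any one point. It can also use their differences at no extra cost.

Call a finite family $\cF$ of real functions on $X$ \emph{$s$-sparse} if at every point at most $s$ of them are nonzero. We say that $\cF$ \emph{serves} a pair $u,v$ \emph{with gap} $\tau$ if there is a $1$-Lipschitz function $h$, which is a member of $\cF$ or a difference of two members, such that $|h(u)-h(v)|\ge\tau$.

\begin{lemma}\label{lem:compress}
Let $\cF$ be an $s$-sparse family of $2$-Lipschitz functions on an $n$-point metric space $X$. Suppose that $\cF$ serves every pair $u\ne v$ with gap $d(u,v)/D$. Then for every $\eps\in(0,1]$,
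\[
\dim\big(X,(1+\eps)D\big)=O(\eps^{-2}D^2s\log n)~.
\]
\end{lemma}
\begin{proof}
Define $\Phi:X\to\R^{\cF}$ by $\Phi(x)=(\varphi(x))_{\varphi\in\cF}$. The vector $\Phi(x)-\Phi(y)$ has at most $2s$ nonzero entries, so $\|\Phi(x)-\Phi(y)\|_2\le2\sqrt{2s}\cdot d(x,y)$. The function serving a pair $u,v$ can be written as $h_{uv}=\langle a_{uv},\Phi(\cdot)\rangle$, where $\|a_{uv}\|_2\le\sqrt2$.

Apply the Johnson--Lindenstrauss lemma with $\delta=\eps/(16D\sqrt s)$ to the $O(n^2)$ vectors $a_{uv}$ and $\Phi(x)-\Phi(y)$. We obtain a linear map $\Pi$ into $\R^m$, for $m=O(\eps^{-2}D^2s\log n)$, such that $f=\Pi\circ\Phi$ satisfies
\[
\Big|\langle\Pi a_{uv},f(x)-f(y)\rangle-\big(h_{uv}(x)-h_{uv}(y)\big)\Big|\le\frac{\eps}{4D}\cdot d(x,y)
\]
for all $u\ne v$ and all $x,y$. Equip $\R^m$ with the seminorm $\|w\|=\max_{u\ne v}|\langle\Pi a_{uv},w\rangle|$. Every $h_{uv}$ is $1$-Lipschitz, and $h_{xy}$ serves the pair $x,y$, so
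\[
\frac{1-\eps/4}{D}\cdot d(x,y)\le\|f(x)-f(y)\|\le(1+\eps/4)\cdot d(x,y)~.
\]
Since $\frac{1+\eps/4}{1-\eps/4}\le1+\eps$, passing to the quotient by the kernel of the seminorm proves the lemma.
\end{proof}

Our gain over $\ell_\infty$ comes from raising a function near $u$ while lowering it near $v$. For $c\in X$ and $r\ge0$, the \emph{cone} $\varphi_{c,r}(x)=(r-d(x,c))_+$ is $1$-Lipschitz. Two cones that are far enough apart can be subtracted without increasing the Lipschitz constant.

\begin{claim}\label{clm:cones}
If $r+r'\le d(c,c')$, then $h=\varphi_{c,r}-\varphi_{c',r'}$ is $1$-Lipschitz.
\end{claim}
\begin{proof}
The two cones have disjoint supports. If one of them vanishes at both $x$ and $y$, then clearly $|h(x)-h(y)|\le d(x,y)$. Otherwise, we may assume that $x$ lies in the first support and $y$ in the second. Then
\[
0\le h(x)-h(y)=r+r'-d(x,c)-d(y,c')\le d(c,c')-d(x,c)-d(y,c')\le d(x,y)~.\qedhere
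\]
\end{proof}

\subsection{Embedding General Metrics}
To obtain a sparse family we need the following sampling lemma. Both parts are due, up to logarithmic factors, to Thorup and Zwick~\cite{TZ05,TZ01}. We include a proof of the form that we use.

\begin{lemma}\label{lem:sample}
Let $X$ be an $n$-point metric space, and let $N\ge1$ be an integer.
\begin{enumerate}
\item[(1)] Every nonempty $Y\subseteq X$ has a nonempty subset $S$ of size at most $N$ such that for all $x\in X$,
\[
\big|\{c\in Y\mid d(x,c)<d(x,S)\}\big|\le2|Y|\ln n/N~.
\]
\item[(2)] There is a nonempty $A\subseteq X$ of size at most $N\log(2n)$ such that for all $c\in X$,
\[
\big|\{x\in X\mid d(x,c)<d(x,A)\}\big|\le4n\ln n/N~.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $q=\lfloor2|Y|\ln n/N\rfloor+1$. If $q>|Y|$, any single point will do. Otherwise, let $S$ consist of $N$ independent uniform samples from $Y$. For a given $x$, the probability that $S$ misses the $q$ points of $Y$ nearest to $x$ (with ties broken arbitrarily) is at most $\exp(-qN/|Y|)\le n^{-2}$. So with positive probability this happens for no $x$. In that case, at most $q-1$ points of $Y$ are strictly closer to $x$ than $S$ is.

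For (2), start with $A=\emptyset$ and $Y=X$. In each round, apply (1) to $Y$ and add $S$ to $A$. Now at most $2n|Y|\ln n/N$ pairs $(x,c)\in X\times Y$ have $d(x,c)<d(x,A)$. Hence at most half of the points $c\in Y$ violate the required bound, and we replace $Y$ by these points. Enlarging $A$ never creates a new violation, and $Y$ is empty after at most $\lfloor\log n\rfloor+1$ rounds.
\end{proof}

\begin{theorem}\label{thm:normUB}
For every integer $k\ge2$ and $\eps\in(0,1]$, every $n$-point metric space embeds with distortion $(1+\eps)(2k-2)$ into a normed space of dimension $O(\eps^{-2}k^3n^{1/k}\log^2n)$.
\end{theorem}
\begin{proof}
For $1\le i\le k-1$, set $N_i=\lceil n^{1-i/k}\rceil\cdot\lceil\log(2n)\rceil$. Let $A_1$ be given by part (2) of Lemma~\ref{lem:sample} with $N=\lceil n^{1-1/k}\rceil$. For $1\le i\le k-2$, let $A_{i+1}\subseteq A_i$ be given by part (1) with $Y=A_i$ and $N=N_{i+1}$. Then $|A_i|\le N_i$ for all $i$. The family $\cF$ consists of the following $2$-Lipschitz functions:
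\begin{enumerate}
\item[(a)] for each $u\in X$, the cone $\varphi_u=\varphi_{u,d(u,A_1)}$;
\item[(b)] for each $1\le i\le k-2$, the function $d(\cdot,A_{i+1})$, and the functions $\psi_{i,c}=\big(d(\cdot,A_{i+1})-d(\cdot,c)\big)_+$ for $c\in A_i$;
\item[(c)] for each $c\in A_{k-1}$, the function $d(\cdot,c)$.
\end{enumerate}

\paragraph{Sparsity.}
Fix $x\in X$. We have $\varphi_u(x)\ne0$ only if $d(u,x)<d(u,A_1)$, and by part (2) this holds for at most $4n^{1/k}\ln n$ points $u$. For each $i$, part (1) shows that $\psi_{i,c}(x)\ne0$ for at most $2N_i\ln n/N_{i+1}\le4n^{1/k}\ln n$ points $c$. There are $O(n^{1/k}\log n)$ functions of type (c). Thus $\cF$ is $O(k\,n^{1/k}\log n)$-sparse.

\paragraph{Serving a pair.}
Fix $u\ne v$, and set $\Delta=d(u,v)$ and $\tau=\Delta/(2k-2)\le\Delta/2$. By Lemma~\ref{lem:compress}, it remains to show that $\cF$ serves $u,v$ with gap $\tau$. Let $r_i=\min\{d(u,A_i),d(v,A_i)\}$.

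Suppose first that $r_1\ge\tau/2$. If $d(u,A_1)\ge\tau$, then $\varphi_u(u)-\varphi_u(v)=\min\{d(u,A_1),\Delta\}\ge\tau$. The case $d(v,A_1)\ge\tau$ is symmetric. Otherwise the radii of $\varphi_u$ and $\varphi_v$ both lie in $[\tau/2,\tau)$, and so their sum is less than $\Delta$. By Claim~\ref{clm:cones}, $h=\varphi_u-\varphi_v$ is $1$-Lipschitz, and $h(u)-h(v)=d(u,A_1)+d(v,A_1)\ge\tau$.

Suppose next that $r_1<\tau/2$. Let $i\le k-1$ be the largest index with $r_i<(i-\frac12)\tau$. By symmetry, we may assume that $d(u,c)=r_i$ for some $c\in A_i$. Since $2r_i<(2k-3)\tau=\Delta-\tau$,
\[
d(v,c)\ge\Delta-r_i\ge r_i+\tau~.
\]
If $i=k-1$, then $d(\cdot,c)$ serves the pair. If $i<k-1$, then $d(v,A_{i+1})\ge r_{i+1}\ge(i+\frac12)\tau>r_i+\tau$ by the maximality of $i$. In this case the function
\[
h=d(\cdot,A_{i+1})-\psi_{i,c}=d(\cdot,A_{i+1}\cup\{c\})
\]
is $1$-Lipschitz, and it has $h(u)\le r_i$ and $h(v)\ge r_i+\tau$.
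\end{proof}

\begin{corollary}\label{cor:norms}
For every fixed $D\ge1$,
\[
\Omega\big(n^{1/\lfloor D\rfloor}\big)\le\dim(n,D)\le O\big(n^{1/\lceil D/2\rceil}\log^2n\big)~.
\]
In particular, $\dim(n,D)=\tilde\Theta(\sqrt n)$ for $2<D<3$. Moreover, if $2j<D<2j+1$ for an integer $j\ge1$, then $\dim(n,D)=\tilde O(n^{1/(j+1)})$ while $\dim_\infty(n,D)=\Omega(n^{1/j})$.
\end{corollary}
\begin{proof}
The lower bound is Theorem~\ref{thm:normLB} with $k=\lfloor D\rfloor$. For $D\le2$, the upper bound follows from the isometric embedding into $\ell_\infty^n$. For $D>2$, use Theorem~\ref{thm:normUB} with $k=\lceil D/2\rceil$, which satisfies $2k-2<D$. The bound on $\dim_\infty$ is Theorem~\ref{thm:linfty} with $k=j$.
\end{proof}

\section{Homogeneous Metrics}\label{sec:hom}
The proof of Theorem~\ref{thm:normUB} uses two opposite cones only at the lowest level of the hierarchy. When balls of equal radius have similar sizes, cones form a sparse family at every level, and the distortion drops to $k$. Say that $X$ has \emph{$K$-uniform growth} if $|B(x,r)|\le K\cdot|B(y,r)|$ for all $x,y\in X$ and $r\ge0$. A homogeneous space has $1$-uniform growth.

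\begin{theorem}\label{thm:hom}
For every integer $k\ge1$ and $\eps\in(0,1]$, every $n$-point metric space with $K$-uniform growth embeds with distortion $(1+\eps)k$ into a normed space of dimension $O(K\eps^{-3}k^3n^{1/k}\log^2n)$.
\end{theorem}
\begin{proof}
For $0\le i\le k-1$, let $\rho_i$ be the least $r\ge0$ such that every ball $B(x,r)$ has at least $n^{i/k}$ points, and let $\rho_k=\infty$. Then $0=\rho_0\le\rho_1\le\dots\le\rho_{k-1}$. For $i\le k-2$, set $w_i=\rho_{i+1}-\rho_i$.

\paragraph{The family.}
For $0\le i\le k-1$, every open ball of radius $\rho_{i+1}$ has at most $Kn^{(i+1)/k}$ points. This is trivial if $i=k-1$ or if the ball is empty. Otherwise it equals a closed ball of some radius $r<\rho_{i+1}$, and some ball of radius $r$ has fewer than $n^{(i+1)/k}$ points, so uniform growth gives the bound.

Form $A_i$ by including each point independently with probability $\min\{1,3n^{-i/k}\ln n\}$, and let $\mu=3Kn^{1/k}\ln n$. For a given $x$, the set $A_i$ misses $B(x,\rho_i)$ with probability at most $n^{-3}$. The number of points $c\in A_i$ with $d(x,c)<\rho_{i+1}$ has expectation at most $\mu$, so by Chernoff's bound it exceeds $6\mu$ with probability at most $2^{-6\mu}\le n^{-3}$. By a union bound, for each $i$ we can fix $A_i$ such that
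\begin{equation}\label{eq:net}
\forall x\in X,\qquad d(x,A_i)\le\rho_i\quad\text{and}\quad\big|\{c\in A_i\mid d(x,c)<\rho_{i+1}\}\big|\le6\mu~.
\end{equation}
In particular, $|A_{k-1}|\le6\mu$.

Let $Q=\lceil8/\eps\rceil$. The family $\cF$ consists of the functions $d(\cdot,c)$ for $c\in A_{k-1}$, together with the cones
\[
\varphi_{c,\;\rho_i+qw_i/Q}\qquad\text{for }0\le i\le k-2,\quad c\in A_i,\quad q\in\{0,1,\dots,Q\}~.
\]
A cone of level $i$ has radius at most $\rho_{i+1}$. Hence by~\eqref{eq:net}, $\cF$ is $O(kQ\mu)$-sparse.

\paragraph{Serving a pair.}
Fix $u\ne v$, and set $\Delta=d(u,v)$, $\tau=\Delta/k$ and $T=(\Delta-\tau)/2=(k-1)\tau/2$. We show that $\cF$ serves $u,v$ with gap $(1-2/Q)\tau$. If $\rho_{k-1}\le T$, take $c\in A_{k-1}$ with $d(u,c)\le T$. Then $d(v,c)-d(u,c)\ge\Delta-2T=\tau$, as required. From now on assume that $\rho_{k-1}>T$, which forces $k\ge2$. We will place cones near $u$ and $v$, possibly of different levels.

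\begin{claim}\label{clm:levels}
There are $i,j\in\{0,\dots,k-2\}$ with $\rho_i+\rho_j\le T$ and $w_i+w_j\ge\tau$.
\end{claim}
\begin{proof}
The $k-1$ disjoint intervals $[\rho_i,\rho_{i+1})$, for $0\le i\le k-2$, cover $[0,T]$. Let $w(t)$ be the length of the one containing $t$. Each interval contributes at most $1$ to $\int_0^Tdt/w(t)$, and so
\[
\int_0^T\Big(\frac1{w(t)}+\frac1{w(T-t)}\Big)dt\le2(k-1)=T\cdot\frac4\tau~.
\]
Thus the integrand is at most $4/\tau$ for some $t\in[0,T]$. By the inequality between the arithmetic and harmonic means, $w(t)+w(T-t)\ge\tau$. Take $i$ and $j$ to be the indices of the intervals containing $t$ and $T-t$.
\end{proof}

Choose $c\in A_i$ with $d(u,c)\le\rho_i$, and $c'\in A_j$ with $d(v,c')\le\rho_j$. Since $\Delta\ge2\rho_i+2\rho_j+\tau$, the triangle inequality gives
\begin{equation}\label{eq:apart}
d(v,c)\ge\rho_i+\tau,\qquad d(u,c')\ge\rho_j+\tau,\qquad d(c,c')\ge\rho_i+\rho_j+\tau~.
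\end{equation}
If $w_i\ge\tau$, then the single cone $h=\varphi_{c,\rho_{i+1}}$ serves the pair, because
\[
h(u)-h(v)=\min\{\rho_{i+1},d(v,c)\}-d(u,c)\ge\tau~.
\]
The case $w_j\ge\tau$ is symmetric. In the remaining case, $\tau\le w_i+w_j<2\tau$. Let $q$ be the largest integer with $\frac qQ(w_i+w_j)\le\tau$. Then $0\le q\le Q$ and $\frac qQ(w_i+w_j)\ge(1-2/Q)\tau$. Set
\[
h=\varphi_{c,\;\rho_i+qw_i/Q}-\varphi_{c',\;\rho_j+qw_j/Q}~.
\]
By~\eqref{eq:apart}, the two radii sum to at most $d(c,c')$, so $h$ is $1$-Lipschitz by Claim~\ref{clm:cones}. Also by~\eqref{eq:apart}, the first cone vanishes at $v$ and the second vanishes at $u$. Therefore $h(u)-h(v)\ge\frac qQ(w_i+w_j)\ge(1-2/Q)\tau$.

Finally, since $2/Q\le\eps/4$, we may apply Lemma~\ref{lem:compress} with $D=k/(1-\eps/4)$ and with $\eps/4$ in place of $\eps$. The distortion is at most $(1+\eps)k$, and the dimension is $O(\eps^{-2}k^2\cdot kQ\mu\cdot\log n)$, as claimed.
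\end{proof}

Theorems~\ref{thm:normLB} and~\ref{thm:hom}, both with $k=\lfloor D\rfloor$, give matching exponents.

\begin{corollary}\label{cor:hom}
For every fixed non-integer $D>1$, the maximum of $\dim(X,D)$ over homogeneous metric spaces $X$ with at most $n$ points is $\tilde\Theta(n^{1/\lfloor D\rfloor})$.
\end{corollary}

\section{Conclusions and Open Questions}
For Question~\ref{q:linfty}, the answer is positive: the exponent in Matou\v{s}ek's embedding is optimal at every distortion, whether or not the girth conjecture holds. For Question~\ref{q:norms}, a norm adapted to the metric is polynomially better than $\ell_\infty$ on infinitely many intervals of distortions. We found the exact exponent for general metrics when $2<D<3$, and for homogeneous metrics at every non-integer $D$.

The following questions remain open.
\begin{enumerate}
\item What is the exponent of $\dim(n,D)$ for $D=2$ and for $D\ge3$? For example, when $3<D<4$ it lies between $1/3$ and $1/2$. By Theorem~\ref{thm:hom}, improving our lower bound at a non-integer $D$ would require spaces whose growth is polynomially non-uniform.
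\item Is the logarithmic factor in Corollary~\ref{cor:linfty} needed when $k\ge2$?
\item Do distance labelings with distortion below $2k+1$ require labels of size $n^{1/k-o(1)}$ for every $k$? Our argument says nothing about this, since distances in $X_{n,k}$ are determined by $p$, $k$ and the names of the two vertices.
\end{enumerate}

\end{document}
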